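# The unit ball of Hilbert space is bi-Lipschitz equivalent to its sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the closed unit ball of an infinite-dimensional Hilbert space is bi-Lipschitz equivalent to its unit sphere, and that a closed half-space is bi-Lipschitz equivalent to the whole space. The same holds in every Banach space containing a complemented copy of $\ell_p$, $1\le p<\infty$, or of $c_0$. The balls of these spaces are therefore Lipschitz homogeneous, and they admit Lipschitz involutions without approximate fixed points.

## 1. Introduction

All spaces are real. We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of $X$, and $A\sim B$ if there is a bi-Lipschitz bijection from $A$ onto $B$.

### Previous results

Klee [K1] proved that the ball and the sphere of $\ell_2$ are homeomorphic. In the Lipschitz category, Nowak [No] proved for certain spaces that $S_X$ is a Lipschitz *retract* of $B_X$. Benyamini and Sternfeld [BS] proved this for all infinite-dimensional normed spaces; see also [LS] and [BL, Chapter 9].

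Two questions remained open, even for Hilbert space:

* Is $B_X\sim S_X$?
* Is $X$ bi-Lipschitz equivalent to a closed half-space?

Nahum [Na] related the first question to Lipschitz homogeneity of the ball. Ives [I], who calls both questions well-known open problems, proved that they are equivalent in Hilbert space. Recent work [O1, O2] constructs bi-Lipschitz equivalences between non-isomorphic separable Banach spaces, but there neither side has a boundary. To my knowledge, no infinite-dimensional Banach space was known whose ball and sphere are even uniformly homeomorphic.

### New results

**Theorem A.** *Let $X$ be a Banach space with a complemented subspace isomorphic to $\ell_p$, $1\le p<\infty$, or to $c_0$. Then:*

1. *There is a positively homogeneous bi-Lipschitz bijection from $X$ onto $X\times[0,\infty)$. Every closed half-space of $X$ is bi-Lipschitz equivalent to $X$.*
2. *$B_X\sim S_X$.*

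This covers all infinite-dimensional Hilbert spaces and $L_p(\mu)$ spaces with $1\le p<\infty$. It also covers $C(K)$ for infinite compact metric $K$, and all infinite-dimensional Lipschitz-free spaces [CDW, AACD]. Some hypothesis on $X$ is necessary (Section 7).

**Corollary B.** *Let $X$ be as in Theorem A.*

1. *There is $L$ such that any point of $B_X$ can be sent to any other by an $L$-bi-Lipschitz bijection of $B_X$.*
2. *The circle group acts on $B_X$ by uniformly Lipschitz maps $T_\zeta$ with $\|T_\zeta x-x\|\ge c|\zeta-1|$ for all $x$ and $\zeta$, where $c>0$. In particular, $B_X$ has Lipschitz self-maps of every period $n\ge2$ without approximate fixed points.*

Part 2 answers the question from metric fixed point theory of whether a Lipschitz involution of a ball must have a fixed point; see [GK] for background.

**Corollary C.**

1. *Each of $\ell_p$, $1\le p<\infty$, and $c_0$ is bi-Lipschitz equivalent to its positive cone.*
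2. *If an infinite-dimensional Banach space has an unconditional basis and finite cotype, then its ball and sphere are uniformly homeomorphic.*

### Method

Our first step loosely resembles a construction of Albiac, Ansorena, Cúth and Doucha [AACD]. They find $\ell_p$ inside a Lipschitz-free $p$-space by using truncated distance functions to turn the increments of a monotone sequence of radii into disjointly supported vectors. When the copy of $\ell_p$ is complemented, it absorbs further summands, as in Pełczyński's decomposition method.

We work with the monotone sequence of tail norms of a point $x$, truncated at a scale $t$. The result is a copy of $\ell_p$ that depends on $(x,t)$ in a Lipschitz way. Absorbing a summand into this moving copy displaces points by only $O(t)$. This lets us cover the space, at every scale, by two product neighbourhoods which we call tubes (Sections 3–5).

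A scale-controlled version of the Mazur–Brown argument [Ma, Br], that a closed manifold covered by two open cells is a sphere, then finishes the proof (Section 6). We also use Klee's shear trick [K2]. Point-dependent absorption has a topological ancestor in [AS]. The proof of Theorem A is self-contained.

## 2. Conventions and tubes

Products carry the sum norm. The letter $C$ denotes constants that depend neither on the points nor on the scale $t>0$.

A *cone* is a subset of $X\times(0,\infty)$, with $X$ a Banach space, that is invariant under multiplication by positive scalars.

* A *family* is a positively homogeneous map $(x,t)\mapsto f_t(x)$ from a cone to a Banach space which is Lipschitz **jointly in $(x,t)$**.
* A family is *bounded* if $\|f_t(x)\|\le Ct$. A *field* is a bounded family defined on all of $X\times(0,\infty)$.
* A family is *bi-Lipschitz* if $\hat f(x,t)=(f_t(x),t)$ is a bi-Lipschitz embedding.
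* An *automorphism* of $X$ is a bi-Lipschitz family of bijections $f_t:X\to X$. Automorphisms form a group under composition at each $t$.

A map $q$ on a cone is *tame* if $tq$ is a bounded family. Equivalently, $q$ is bounded, invariant under dilations, and satisfies
$$\|q(x,t)-q(x',t')\|\le C\,\frac{\|x-x'\|+|t-t'|}{t}.$$

We use three elementary rules without comment.

* A function of finitely many tame maps is tame if it is Lipschitz on their joint range. This includes products.
* Let $u$ be a real-valued family, and let $\theta:\mathbb R\to\mathbb R$ be Lipschitz and constant near $+\infty$ and near $-\infty$. Then $\theta(u/t)$ is tame, with constants depending only on $\theta$ and $\operatorname{Lip}(u)$. To see this, truncate $u$ at $\pm Rt$ for large $R$.
* All these classes are preserved when $t$ is replaced by a fixed positive multiple of $t$.

**Lemma 1.** *Let $f$ be a continuous map from a convex set into a Banach space. If $f$ is $L$-Lipschitz on each of countably many Borel sets covering its domain, then $f$ is $L$-Lipschitz.*

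*Proof.* Parametrize a segment by arc length, $\gamma:[0,l]\to\operatorname{dom}f$, and put $u(s)=\|f(\gamma(s))-f(\gamma(0))\|$. Partition $[0,l]$ into countably many Borel sets on which $u$ is $L$-Lipschitz. Then $u([0,l])$ has outer measure at most $Ll$. By continuity it contains $[0,u(l)]$. ∎

**Definition.** A *tube* in a Banach space $E$ is a bi-Lipschitz family
$$\varphi_t(z,w)\in E\qquad(z,w\in E,\ \|w\|<t)$$
such that $\|\varphi_t(z,w)-z\|\le Ct$ and the image of $\hat\varphi$ is open in $E\times(0,\infty)$. Put
$$T_t(r)=\varphi_t\{\|w\|<rt\}\quad(r\le1),\qquad T_t[r]=\varphi_t\{\|w\|\le rt\}\quad(r<1).$$
The *core* of the tube is $T_t[0]$.

Let $\hat T(r)$ and $\hat T[r]$ be the corresponding subsets of $E\times(0,\infty)$. The first is open. The second is closed in $E\times(0,\infty)$, because $E$ is complete and $\hat\varphi$ is bi-Lipschitz.

**Lemma 2.** *Let $\varphi$ be a tube and let $r<1$.*

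(a) *There is $\delta>0$ such that $y\in T_t[r]$ and $\|y'-y\|+|t'-t|\le\delta t$ imply $y'\in T_{t'}(1)$.*

(b) *A bi-Lipschitz family of bijections of $T_t(1)$ that is the identity off $T_t[r]$ extends, by the identity, to an automorphism of $E$.*

(c) *There are fields $\xi,\omega$ such that $z=y+\xi_t(y)$ and $w=\omega_t(y)$ whenever $y=\varphi_t(z,w)$ and $\|w\|\le t/2$.*

*Proof.* (a) Fix $r'\in(r,1)$. Since $\hat\varphi^{-1}$ is Lipschitz, for small $\delta$ every point of the segment from $(y,t)$ to $(y',t')$ that lies in $\hat T(1)$ lies in $\hat T[r']$. These points form a nonempty, open and closed subset of the segment.

(b) The extension and its inverse are Lipschitz on $\hat T(1)$ and on the complement of $\hat T[r]$. These open sets cover $E\times(0,\infty)$, so Lemma 1 applies.

(c) On $\hat T(1)$, multiply $z-y$ and $w$ by $\theta(\|w\|/t)$, where $\theta$ is Lipschitz, equals $1$ on $(-\infty,1/2]$ and vanishes on $[3/4,\infty)$. Extend by zero and argue as in (b). ∎

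## 3. A moving copy of $\ell_p$

Let $U$ be $\ell_p$ or $c_0$. In Sections 3–5, $E$ is the isometric copy of $U$ consisting of matrices $(x_{jk})_{j,k\ge1}$. For a column $c$ and a row $v$ we have $\|c\otimes v\|=\|c\|\|v\|$.

Let $\tau_j(x)$ be the norm of the part of $x$ in rows $j,j+1,\dots$. Each $\tau_j$ is a 1-Lipschitz seminorm, and $\tau_j(x)$ decreases to $0$. Put
$$\mu_j(x,t)=m(\tau_j(x)/t),\qquad m(r)=\min\{1,\max\{2-r,0\}\}.$$
Then $\mu=(\mu_j)$ is a tame map into $\ell_\infty$. It equals $1$ where $\tau_j(x)\le t$ and vanishes where $\tau_j(x)\ge2t$.

**Lemma 3.** *There is a tame map $c:E\times(0,\infty)\to S_U$ such that $c(x,t)$ is supported on $\{j:\tau_j(x)<2t\}$.*

*Proof.* Let $r_j$ be the norm of row $j$ of $x$. Put
$$b_1=1,\qquad b_j=\min\{r_{j-1}/t,1\}\quad(j\ge2),\qquad d_j=b_j\,\mu_j(x,t).$$
If $n$ is the first index with $\tau_n(x)<Rt$, then
$$\|(b_j)_{j\ge n}\|\le1+R.\tag{1}$$
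In particular $\|d\|\le3$.

Now let $n$ be the first index with $\tau_n(x)\le t$, so that $d_j=b_j$ for $j\ge n$. If $n=1$, then $d_1=1$. Otherwise $(r_{j-1}/t)_{j\ge n}$ has norm greater than $1$, and truncating its entries at $1$ leaves norm at least $1$. Thus $\|d\|\ge1$.

It remains to show that $d$ is tame, for then $c=d/\|d\|$ works. Consider a second point $(x',t')$ and put $\Delta=(\|x-x'\|+|t-t'|)/t$. As $d$ is bounded, we may assume $\Delta\le1/2$. Both $\mu$ and $\mu'$ are then supported where $\tau_j(x)<4t$. Also $b_1=b_1'$, and for $j\geq 2$,
$$|b_j-b_j'|\le2\Delta b_j+2|r_{j-1}-r'_{j-1}|/t.$$
By (1) with $R=4$,
$$\|d-d'\|\le\|b(\mu-\mu')\|+\|(b-b')\mu'\|\le5\|\mu-\mu'\|_\infty+12\Delta\le C\Delta.\qquad∎$$

The moving copy of $U$ is $c\otimes U$. We also need a coordinate along it. In Hilbert space the next lemma is satisfied by $\nu(c,h)=\langle h,c\rangle$.

**Lemma 4.** *There is a function $\nu:S_U\times U\to\mathbb R$, positively homogeneous in the second variable, such that*
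$$\nu(c,h+\lambda c)=\nu(c,h)+\lambda,\qquad|\nu(c,h)|\le3\|h\|,$$
$$|\nu(c,h)-\nu(c',h')|\le9\|h-h'\|+21\|h\|\|c-c'\|.$$

*Proof.* Put $D=\operatorname{dist}(h,\mathbb Rc)$ and $F(\lambda)=\|h-\lambda c\|-2D$. Let $\nu(c,h)$ be the midpoint of the interval $I=\{F\le0\}\subset[-3\|h\|,3\|h\|]$. Only the last estimate needs proof.

Outside $I$ we have $F(\lambda)\ge\frac13\operatorname{dist}(\lambda,I)$. This is clear if $D=0$. If $D>0$, it follows from convexity, because $F$ has minimum $-D$ at a point within $3D$ of both endpoints of $I$. Hence, if two such functions differ by at most $\eta$ on $I\cup I'$, the midpoints differ by at most $3\eta$.

When only $h$ changes, we may take $\eta=3\|h-h'\|$. When only $c$ changes, the minimizers have modulus at most $2\|h\|$, so $|D-D'|\le2\|h\|\|c-c'\|$. We may then take $\eta=7\|h\|\|c-c'\|$. ∎

For a matrix $h$, apply $\nu(c,\cdot)$ to each column. This gives a row $\nu(c,h)\in U$. The same estimates hold, and $\nu(c,h+c\otimes v)=\nu(c,h)+v$.

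## 4. Two tubes that cover $E$

Split the column indices into two infinite sets $I_1,I_2$, and choose $k_i\in I_i$. Let $P_i$ be the projection onto the columns in $I_i$. Let $Q_i$ be the projection onto the columns in $I_{3-i}\setminus\{k_{3-i}\}$. Define
$$N^i_t(x)=\tau_n(Q_ix),\quad\text{where $n$ is the first index with }\tau_n(x-Q_ix)<t/12,$$
$$V^i_t=\{x:\ \text{for all }j,\ \ \tau_j(P_ix)<t/3\Rightarrow\tau_j(x)\le t\}.$$
Then
$$E=V^1_t\cup V^2_t.\tag{2}$$
Indeed, suppose $x$ violates the two conditions at indices $j_1$ and $j_2$. At $j=\max\{j_1,j_2\}$ we would have $t<\tau_j(x)<2t/3$.

**Proposition 5.** *For $i=1,2$ there is a tube $\varphi^i$ with the following properties.*

(a) *$N^i_t\le C_1t$ on $T^i_t(1)$, for a constant $C_1$.*

(b) *$V^i_t\subset T^i_t(1/2)$.*

(c) *If $\tau_n(P_ix)\ge t$ and $\tau_n(x-P_ix)\le t$, then $\|\varphi^i_t(x,0)-x\|\le C\,\tau_n(x-P_ix)$.*

*Proof.* We drop the index $i$. Let $e$ be the unit row in column $k_{3-i}$. This column belongs to neither $P$ nor $Q$.

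**Step 1: absorption.** Let $W$ be the space of rows supported on the columns of $Q$. Fix a linear isomorphism $J:W\times E\to W$. Write $x=a+h$ with $h=Qx$, and put
$$c=c(a,t/48),\qquad\mu=\mu(a,t/24),\qquad v=\nu(c,\mu h)\in W.$$
Here $\mu h$ is obtained by multiplying row $j$ of $h$ by $\mu_j$. We have $\mu=1$ on the support of $c$, and $\mu$ is supported where $\tau_j(a)<t/12$. In particular $\|v\|\le3N_t(x)$. Define
$$\psi_t(x,u)=x+c\otimes\bigl(J(v,u)-v\bigr)\qquad(x,u\in E).$$

This operation leaves $a$, $c$ and $\mu$ unchanged, and replaces $v$ by $J(v,u)$. So $\psi_t:E\times E\to E$ is a bijection. Explicitly, if $c$ and $v$ are computed from $y$ and $J^{-1}v=(v_0,u)$, then
$$\psi_t^{-1}(y)=\bigl(y+c\otimes(v_0-v),\,u\bigr).$$
Both formulas are continuous in all variables, so $\hat\psi$ is a homeomorphism onto $E\times(0,\infty)$. There is $C_0\ge1$ such that, for $y=\psi_t(x,u)$,
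$$\|y-x\|\le C_0\bigl(N_t(x)+\|u\|\bigr),\qquad\|y-x\|+\|u\|\le C_0N_t(y).\tag{3}$$

Fix $R$. We claim that $\mu h$ is a bounded family on the cone $\{N_t(x)\le Rt\}$. Take two points of this cone, labelled so that the indices in the definition of $N$ satisfy $n\le n'$. Then $\mu-\mu'$ is supported in rows $\ge n$, so
$$\|\mu h-\mu'h'\|\le\|\mu-\mu'\|_\infty Rt+\|h-h'\|\le C(\|x-x'\|+|t-t'|).$$
This proves the claim. By Lemma 4, $v/t$ is tame on this cone.

Thus $\psi$ is a family on $\{N_t(x)\le Rt,\ \|u\|\le Rt\}$, and $\psi^{-1}$ is a family on $\{N_t(y)\le Rt\}$, for every $R$. Since $a$ is unchanged, we also have $N_t(y)\le N_t(x)+\|y-x\|$. Together with (3), this shows that
$$\psi\text{ is a bi-Lipschitz family on }\{N_t(x)\le Rt,\ \|u\|\le Rt\}\text{ for every }R.\tag{4}$$

**Step 2: moving into the good region.** Put $A=C_0+2$ and
$$\beta_t(x)=\inf_j\max\{\tau_j(Px),\,At-\tau_j(x)\},\qquad g_t(x)=3t\,m\bigl(6\beta_t(x)/t\bigr)\,c(x,t)\otimes e.$$
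Then $\beta$ is a family and $g$ is a field, with $Pg=Qg=0$. Since $g$ vanishes where $\beta\ge t/3$,
$$g_t(x)=0\quad\text{if, for all }j,\quad\tau_j(Px)<t/3\Rightarrow\tau_j(x)\le(A-1)t.\tag{5}$$

We claim that
$$\|x'-x-g_t(x)\|\le t/12\quad\Longrightarrow\quad N_t(x')\le(A+1)t.\tag{6}$$
Suppose $\tau_j(x'-Qx')<t/12$. Then
$$\tau_j\bigl(x-Qx+g_t(x)\bigr)<t/6,\tag{7}$$
and in particular $\tau_j(Px)<t/6$. There are two cases.

* If $\beta_t(x)\ge t/6$, the definition of $\beta$ gives $\tau_j(x)\le At$.
* If $\beta_t(x)<t/6$, let $n$ be the first index with $\tau_n(x)<2t$. Now $g_t(x)$ has norm $3t$ and is supported in rows $\ge n$. So $\tau_n(x-Qx+g_t(x))\ge t$. By (7), $j>n$, and hence $\tau_j(x)<2t\le At$.

In both cases $\tau_j(Qx')\le At+t/12$. This proves (6).

**Step 3: the tube.** For a constant $M>0$, to be chosen, let
$$\Lambda_t(z,w)=\Bigl(z+g_t(z)+\tfrac{w}{12},\ \ M\bigl(g_t(z)+\tfrac{w}{12}\bigr)\Bigr).$$
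This is an automorphism of $E\times E$. Its inverse sends $(x,u)$ to
$$z=x-u/M,\qquad w=12\bigl(u/M-g_t(z)\bigr).\tag{8}$$
Let $\varphi_t$ be the restriction of $\psi_t\Lambda_t$ to $\{\|w\|<t\}$. The image of $\hat\varphi$ is open because $\hat\psi\hat\Lambda$ is a homeomorphism. By (6), (4) and (3), $\varphi$ is a tube and satisfies (a).

For (b), let $y\in V_t$ and $(x,u)=\psi_t^{-1}(y)$. Then $N_t(y)\le t$, so $\|y-x\|+\|u\|\le C_0t$. Since $Px=Py$, (5) gives $g_t(x)=0$. By (8),
$$\|w\|\le12(1+\operatorname{Lip}g)\,C_0t/M.$$
Neither $g$ nor $C_0$ depends on $M$, so we may choose $M$ to make this less than $t/2$.

For (c), the inequality $\tau_j(Px)<t/3$ forces $j>n$, and then $\tau_j(x)\le4t/3$. So $g_t(x)=0$ by (5), and $\varphi_t(x,0)=\psi_t(x,0)$. The index in the definition of $N_t(x)$ also exceeds $n$, so $N_t(x)\le\tau_n(x-Px)$. Now apply (3). ∎

## 5. Separating the cores

**Lemma 6.** *Let $f,k$ be $E$-valued fields on $E$. Put $\iota_t=\mathrm{id}+f_t$, and suppose $(\mathrm{id}+k_t)\circ\iota_t=\mathrm{id}$. Then there is an automorphism $\alpha$ of $E\times E$ which moves points by at most $Ct$, is the identity where $\|w\|\ge t/4$, and satisfies $\alpha_t(z,0)=(\iota_t(z),0)$.*

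*Proof.* Write $\theta=m(8\|w\|/t)$. Compose the following three maps, in the order listed:
$$(z,w)\mapsto(z,\,w+\eta\theta f_t(z)),\qquad(z,w)\mapsto(z+\theta w/\eta,\,w),\qquad(z,w)\mapsto(z,\,w+\eta\theta k_t(z)).$$
For small $\eta>0$, the first and third differ from the identity by fields with Lipschitz constant at most $1/2$. They are automorphisms by the contraction principle. The second is inverted by changing a sign.

Take $\eta$ so small that also $\eta\|f_t\|\le t/8$. Since $k_t(\iota_tz)=-f_t(z)$, the composition acts by
$$(z,0)\mapsto(z,\eta f_t(z))\mapsto(\iota_tz,\eta f_t(z))\mapsto(\iota_tz,0).\qquad∎$$

**Proposition 7.** *There are tubes $\varphi^1,\varphi^2$ in $E$ such that, for all $t>0$,*
$$E=T^1_t(1/2)\cup T^2_t(1/2),\qquad T^1_t[0]\cap T^2_t(1)=T^2_t[0]\cap T^1_t(1)=\emptyset.\tag{9}$$

*Proof.* The tubes of Proposition 5 satisfy the first condition, by (2). We change the core of $\varphi^1$ without changing $T^1_t(1/2)$ or $T^1_t(1)$.

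Let $e$ now be a unit row in one of the columns of $Q_2$. This column belongs to $I_1$. Put $K=C_1+2$ and $s=\eta t$, with $\eta>0$ to be chosen. Write $q=c(z,s)\otimes e$, and define
$$\iota_t(z)=\varphi^1_s\bigl(z+Ktq,\ \tfrac s2q\bigr).$$
Then $\iota-\mathrm{id}$ is a field. By Lemma 2(c), $\iota_t$ has the left inverse
$$y\mapsto y+\xi_s(y)-(2K/\eta)\,\omega_s(y).$$
Let $\alpha$ be given by Lemma 6. Then $\varphi^1\alpha$ is a tube with the same sets $T^1_t(1/2)$ and $T^1_t(1)$. Its core consists of the points $y=\varphi^1_t(x,0)$ with $x=\iota_t(z)$.

Let $n$ be the first index with $\tau_n(z)<2s$. The unit vector $q$ is supported in rows $\ge n$. The displacement bound for $\varphi^1_s$ gives
$$\tau_n(x-Ktq)\le Cs,$$
with $C$ independent of $\eta$. For small $\eta$, Proposition 5(c) therefore applies to $x$. It gives $\tau_n(y-Ktq)\le C's$, with $C'$ also independent of $\eta$.

Choose $\eta$ so that, in addition, $C's<t/12$. Since $Q_2q=q$, we get $\tau_n(y-Q_2y)<t/12$. Hence
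$$N^2_t(y)\ge\tau_n(Q_2y)\ge(K-1)t>C_1t.$$
By Proposition 5(a), $y\notin T^2_t(1)$.

The symmetric modification of $\varphi^2$ completes the proof. ∎

## 6. From two tubes to a half-space

**Proposition 8.** *If a Banach space $E$ has two tubes satisfying (9), then there is a positively homogeneous bi-Lipschitz bijection*
$$\Phi:E\times E\times\mathbb R\to E\times[0,\infty).$$

*Proof.* By (9) and Lemma 2(a), the core of each tube is at distance at least $\delta t$ from the set $T_t[3/4]$ of the other. So we can fix $\varepsilon\in(0,1/4)$ with
$$T^i_t[2\varepsilon]\cap T^{3-i}_t[3/4]=\emptyset\qquad(i=1,2).\tag{10}$$

**Step 1: changing scale near the cores.** Let $\lambda<1$ be close to $1$. Let $\sigma(r)$ equal $\lambda$ for $r\le\varepsilon$, equal $1$ for $r\ge2\varepsilon$, and be affine in between. For either tube, define on $T_t(1)$
$$F_t\bigl(\varphi_t(z,w)\bigr)=\varphi_{\sigma t}(z,\sigma w),\qquad\sigma=\sigma(\|w\|/t).$$
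This is a family. It is the identity off $T_t[2\varepsilon]$ and moves points by at most $Ct$.

We check that it is bi-Lipschitz. The map $p=(z,w,t)\mapsto(z,\sigma w,\sigma t)$ differs from the identity by a map with Lipschitz constant $\eta\le C(1-\lambda)$. Let $L=\operatorname{Lip}(\hat\varphi^{-1})$, and let $F,F'$ be the values corresponding to $p,p'$. Then
$$(1-\eta)\|p-p'\|\le L\bigl(\|F-F'\|+|\sigma t-\sigma't'|\bigr)\le L\bigl(\|F-F'\|+|t-t'|+\eta\|p-p'\|\bigr).$$
This gives the lower bound once $(1+L)\eta<1$.

For $\lambda$ close to $1$, Lemma 2(a) shows that $F_t$ maps $T_t(1)$ into itself. It also shows that each $y\in T_t[2\varepsilon]$ can be written as $y=\varphi_s(z(s),w(s))$ for all $s\in[\lambda t,t]$, with $z(s)$ and $w(s)$ continuous. By the intermediate value theorem, some such $s$ satisfies $s=t\,\sigma(\|w(s)\|/s)$. For this $s$,
$$y=F_t\bigl(\varphi_t(z(s),\,tw(s)/s)\bigr).$$
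So $F_t$ is a bijection of $T_t(1)$, and it extends to an automorphism of $E$ by Lemma 2(b).

Use the same $\lambda$ for both tubes. By (10), the two automorphisms are supported on disjoint sets. Let $F$ now denote their composition. Choose $l$ with $\kappa:=\lambda^l\le\varepsilon$, and put $\Theta_t=F_{\lambda^{l-1}t}\circ\dots\circ F_{\lambda t}\circ F_t$. Then
$$\Theta_t\varphi^i_t(z,w)=\varphi^i_{\kappa t}(z,\kappa w)\qquad(\|w\|\le\varepsilon t,\ i=1,2).\tag{11}$$

**Step 2: comparing the scales $t$ and $\kappa t$.** Change $\|w\|/t$ by a piecewise linear homeomorphism of $[0,1]$, keeping $z$ and the direction of $w$. By Lemma 2(b), this gives automorphisms $R^i$ that are the identity off $T^i_t[3/4]$ and satisfy
$$R^i_t\varphi^i_t(z,w)=\varphi^i_t(z,\kappa w)\qquad(\|w\|\le t/2).$$
The automorphism $\Gamma_t=(R^2_{\kappa t})^{-1}\Theta_tR^1_t$ moves points by at most $Ct$. By (10) and (11),
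$$\Gamma_t\varphi^1_t(z,w)=\varphi^1_{\kappa t}(z,\kappa^2w)\qquad(\|w\|\le t/2),\tag{12}$$
$$\Gamma_t\varphi^2_t(z,w)=\varphi^2_{\kappa t}(z,w)\qquad(\|w\|\le\kappa t/2).\tag{13}$$

**Step 3: the complement of the first tube.** Put
$$\Omega_t=E\setminus T^1_t(1/2),\qquad D_t=(\varphi^2_t)^{-1}(\Omega_t).$$
By (9) and (10), $\varphi^2_t(D_t)=\Omega_t$ and
$$\{\|w\|\le\varepsilon t\}\subset D_t\subset\{\|w\|<t/2\}.\tag{14}$$
By (12),
$$\Gamma_t(\Omega_t)=\Omega_{\kappa t}\ \sqcup\ \varphi^1_{\kappa t}\{\kappa^2t/2\le\|w\|<\kappa t/2\}.$$
Hence
$$G_t=(\varphi^2_t)^{-1}\,\Gamma_t^{-1}\,\varphi^1_{\kappa t}$$
is a well-defined bi-Lipschitz family on $\{\kappa^2t/2\le\|w\|\le\kappa t/2\}$. It moves points by at most $Ct$. By (13), $(\varphi^2_t)^{-1}\Gamma_t^{-1}$ agrees with $(\varphi^2_{\kappa t})^{-1}$ on $\Omega_{\kappa t}$. Therefore
$$D_t=D_{\kappa t}\ \sqcup\ G_t\{\kappa^2t/2\le\|w\|<\kappa t/2\}.\tag{15}$$

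Now compose with an inversion. On $\{\kappa s/2\le\|w\|\le s/2\}$, put
$$\tilde G_s(z,w)=G_s\bigl(z,\ (\kappa s/2)^2\,w/\|w\|^2\bigr).$$
This is a bi-Lipschitz family. By (15), it maps $\{\kappa s/2<\|w\|\le s/2\}$ onto $D_s\setminus D_{\kappa s}$. By (12) and (13), its boundary values are
$$\tilde G_s=(\varphi^2_s)^{-1}\varphi^1_s\ \text{ on }\{\|w\|=s/2\},\qquad\tilde G_s=(\varphi^2_{\kappa s})^{-1}\varphi^1_{\kappa s}\ \text{ on }\{\|w\|=\kappa s/2\}.\tag{16}$$

So we can consistently define $H_t(z,0)=(z,0)$ and
$$H_t(z,w)=\tilde G_{\kappa^nt}(z,w)\qquad(\kappa^{n+1}t/2\le\|w\|\le\kappa^nt/2,\ \ n\ge0).$$
By (14), $\bigcap_nD_{\kappa^nt}=E\times\{0\}$. Thus $H_t$ is a bijection from $\{\|w\|\le t/2\}$ onto $D_t$.

Also by (14), points $(z',w')$ of $D_s\setminus D_{\kappa s}$ satisfy $\varepsilon\kappa s<\|w'\|<s/2$. Consequently, whenever $(z',w')=H_t(z,w)$,
$$C^{-1}\|w\|\le\|w'\|\le C\|w\|,\qquad\|z'-z\|\le C\|w\|.\tag{17}$$

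**Step 4: the map $\Phi$.** For $(z,w,\rho)\in E\times E\times\mathbb R$, put $t=2\|w\|+|\rho|$ and
$$\Phi(z,w,\rho)=\begin{cases}\bigl(\varphi^1_t(z,w),\,t\bigr)&\text{if }t>0,\ \rho\ge0,\\[2pt] \bigl(\varphi^2_tH_t(z,w),\,t\bigr)&\text{if }t>0,\ \rho\le0,\\[2pt] (z,0)&\text{if }t=0.\end{cases}$$
The formulas agree at $\rho=0$, by (16). For fixed $t>0$, the part $\rho>0$ is mapped bijectively onto $T^1_t(1/2)\times\{t\}$, and the part $\rho\le0$ onto $\Omega_t\times\{t\}$. So $\Phi$ is a positively homogeneous bijection.

Cover the domain by $\{t=0\}$ and by the following subsets of $\{t>0\}$:
$$Z_+=\{\rho\ge0\},\qquad Z_\infty=\{\rho<0,\ w=0\},\qquad Z_n=\{\rho\le0,\ \kappa^{n+1}t/2\le\|w\|\le\kappa^nt/2\}\quad(n\ge0).$$
The map $\Phi$ is bi-Lipschitz on each piece, **with a constant independent of the piece**. Indeed, $(z,w,\rho)\mapsto(z,w,t)$ is bi-Lipschitz on each of $\{\rho\ge0\}$ and $\{\rho\le0\}$. Moreover, substituting $s=\kappa^nt$ does not increase the joint Lipschitz constant of $\tilde G_s$ or of $\tilde G_s^{-1}$. By completeness, the sets $Z_+,Z_\infty,Z_n$ and their images are relatively closed in $\{t>0\}$.

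It remains to check that $\Phi$ and $\Phi^{-1}$ are continuous.

* Away from $Z_\infty\cup\{t=0\}$, the cover is locally finite. The image cover is locally finite away from the image of this set, because points of $\Phi(Z_n)$ lie within $C\kappa^nt$ of the closed set $\Phi(Z_\infty)=\hat T^2[0]$. This gives continuity at all these points.
* At points of $Z_\infty$ and $\Phi(Z_\infty)$, continuity follows from (17). For $\Phi^{-1}$ we use that $\hat T^2(\varepsilon)$ is an open neighbourhood of $\hat T^2[0]$ contained in $\Phi\{\rho\le0\}$.
* At $t=0$, continuity in both directions follows from $\|\Phi(z,w,\rho)-(z,0)\|\le Ct$ and $\|w\|+|\rho|\le t$.

The domain and the range are convex. By Lemma 1, both $\Phi$ and $\Phi^{-1}$ are Lipschitz. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** The spaces $E$ and $E\times E\times\mathbb R$ are isomorphic to $U$. So Propositions 7 and 8 give a positively homogeneous bi-Lipschitz bijection $U\to U\times[0,\infty)$. Write $X\cong Y\times U$ and take the product with $\mathrm{id}_Y$. This gives such a bijection $\Phi:X\to X\times[0,\infty)$.

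All closed hyperplanes of $X$ are mutually isomorphic, and one of them is isomorphic to $Y\times U\cong X$. Hence every closed half-space is affinely isomorphic to $X\times[0,\infty)$. This proves part 1.

Let $\Sigma=\{(x,t):t\ge0,\ \|x\|+t=1\}$. The map $x\mapsto(x,1-\|x\|)$ shows that $B_X\sim\Sigma$. By homogeneity, the maps
$$x\mapsto\frac{\Phi(x)}{\|\Phi(x)\|},\qquad q\mapsto\frac{\Phi^{-1}(q)}{\|\Phi^{-1}(q)\|}$$
are mutually inverse bijections between $S_X$ and $\Sigma$. They are Lipschitz because the denominators are bounded below. This proves part 2. ∎

**Proof of Corollary B.** (1) By Theorem A it suffices to treat $S_X$. Let $x,y\in S_X$ have norming functionals $f_1,f_2$. One of $f_1$, $f_2$ and $(f_1+f_2)/2$, call it $f$, satisfies $|f(x)|,|f(y)|\ge1/4$. The operator
$$Tu=u+\frac{f(u)}{f(x)}(y-x)$$
sends $x$ to $y$. Its inverse is obtained by exchanging $x$ and $y$, and both have norm at most $9$. So $u\mapsto Tu/\|Tu\|$ is a bi-Lipschitz bijection of $S_X$, with an absolute constant, sending $x$ to $y$.

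(2) Let $U_{\mathbb C}$ be the complex version of $U$, regarded as a real space. It is isomorphic to $U$. Unit balls of isomorphic spaces are bi-Lipschitz equivalent by radial rescaling. Hence
$$B_X\sim B_Y\times B_{U_{\mathbb C}}\sim B_Y\times S_{U_{\mathbb C}}.$$
Transport the action $\zeta\cdot(y,u)=(y,\zeta u)$ to $B_X$. ∎

**Proof of Corollary C.** (1) A bi-Lipschitz bijection fixing $0$ can be applied coordinatewise in a $U$-sum. A quadrant is equivalent to a half-plane by such a map, so the positive cone satisfies $U^+\sim U\times U^+$. The latter is linearly equivalent to the $U$-sum of countably many copies of $U\times[0,\infty)$. By Theorem A, this is bi-Lipschitz equivalent to the $U$-sum of copies of $U$, which is $U$.

(2) Odell and Schlumprecht [OS] proved that the sphere of such a space is uniformly homeomorphic to $S_{\ell_1}$. The homogeneous extension is a uniform homeomorphism of the balls. Now use $B_{\ell_1}\sim S_{\ell_1}$. ∎

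**Theorem A does not hold for all infinite-dimensional spaces.** This follows from a standard differentiation argument. Let $X$ be the separable reflexive space of Gowers and Maurey [GM], which is not isomorphic to any proper subspace of itself. Locally, $S_X$ is a Lipschitz graph over a hyperplane. If $B_X\sim S_X$, some nonempty open subset of $X$ would therefore embed bi-Lipschitzly into a hyperplane. A Lipschitz map from an open subset of a separable space into a reflexive space is Gâteaux differentiable somewhere [BL, Chapter 6]. The derivative would embed $X$ isomorphically into that hyperplane, which is impossible.
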